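\documentclass[12pt, reqno]{amsart}

\usepackage[a4paper,top=3cm,bottom=2.5cm,left=2.75cm,right=2.75cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Db}{\mathrm{D^b}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Jac}{J}
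\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Rationality of quadric surface bundles of K3 type]{The rationality problem for Verra fourfolds and quadric surface bundles of K3 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which quadric surface bundles of K3 type are rational. These are the bundles over a rational surface whose discriminant cover is birational to a K3 surface $S$ and whose Clifford class $\alpha$ is unramified on $S$. The total space is rational if and only if $(S,\alpha)$ is derived equivalent to an untwisted K3 surface, and this can be read off from a quadratic form over $\bF_2$. In particular, Kuznetsov's rationality conjecture holds for every smooth Verra fourfold. The main new tool is a birational transformation between quadric surface bundles attached to Fourier--Mukai partners of a twisted genus one curve. We also show that birational irrational bundles of K3 type are Fourier--Mukai partners.
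\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A quadric surface bundle over a complex rational surface has a rational section precisely when a certain Brauer class $\alpha$ on its discriminant cover $S$ vanishes. Its total space is then rational. It can also be rational when $\alpha\neq 0$ \cite{ABBV,KS}, and the problem is to say when this happens.

The best known case is that of a cubic fourfold containing a plane, where $S$ is a K3 surface and $\Db(S,\alpha)$ is the Kuznetsov component of the cubic. Kuznetsov conjectured that a cubic fourfold is rational if and only if its Kuznetsov component is the derived category of an untwisted K3 surface \cite{Kuz10}.

Much has recently been learned about this conjecture. Katzarkov, Kontsevich, Pantev and Yu proved that a very general cubic fourfold is irrational \cite{KKPY}. Gu\'er\'e showed that rational cubic fourfolds have associated K3 surfaces \cite{Gue}. A preprint of OpenAI \cite{OAI} disproves the converse, in Hassett divisors of large discriminant. On the other hand, Singh proved the converse for cubic fourfolds containing a plane \cite{Sin}. So the question is now for which fourfolds of K3 type the criterion is correct.

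Jacovskis, Meinsma and Moschetti \cite{JMM} point out that the conjecture also makes sense for \emph{Verra fourfolds}, the double covers of $\bP^2\times\bP^2$ branched in a smooth divisor of bidegree $(2,2)$. They show that special Verra fourfolds are birational to cubic fourfolds, a result obtained independently by Galluzzi and van Geemen. A very general Verra fourfold is irrational \cite[Corollary 28]{Gue}.

In this paper we prove the conjecture for all Verra fourfolds, and for the following larger class. A quadric surface bundle over a rational surface is \emph{of K3 type} if its discriminant cover is birational to a K3 surface $S$ and its Clifford class lies in $\Br(S)$. Such a bundle exists for each K3 surface $S$, each involution of $S$ with rational quotient, and each $\alpha\in\Br(S)_2$. These involutions form $74$ deformation families \cite{Nik83}, one of which consists of the double planes.

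\subsection{Our results}

\subsubsection{The rationality criterion}

A \emph{lift} of $\alpha\in\Br(S)_2$ is a class $b\in H^2(S,\bZ)$ such that $b/2$ is a $B$-field for $\alpha$. We write $T(S,\alpha)$ for the twisted transcendental lattice.

\begin{introthm}[=Theorem \ref{thm: main}]\label{intro: main}
Let $X$ be a quadric surface bundle of K3 type with associated twisted K3 surface $(S,\alpha)$. The following are equivalent.
\begin{enumerate}
\item The fourfold $X$ is rational.
\item There is a K3 surface $S'$ with $\Db(S,\alpha)\simeq\Db(S')$.
\item There is a K3 surface $S'$ and a Hodge isometry $T(S,\alpha)\simeq T(S')$.
\item Either $\alpha=0$, or $\alpha$ has a lift $b$ such that $b^2\equiv 0\pmod 4$ and $b\cdot D$ is odd for some $D\in\NS(S)$.
\end{enumerate}
\end{introthm}

There is no assumption on the Picard rank and no generality assumption. It follows that $X$ is rational whenever $\rho(S)\geq 11$, that this bound is sharp, and that irrational examples occur in exactly $12$ of the $74$ families (Corollaries \ref{cor: rank} and \ref{cor: nikulin}).

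For a Verra fourfold $V$ with transcendental lattice $T(V)$ and Kuznetsov component $\cA_V$, we obtain the following.

\begin{introthm}[=Theorem \ref{thm: verra}]\label{intro: verra}
A smooth Verra fourfold $V$ is rational if and only if $\cA_V\simeq\Db(S')$ for a K3 surface $S'$.

Suppose that one of the two discriminant sextics of $V$ is smooth, with double plane $S$. Then $V$ is rational if and only if one of the projections $V\to\bP^2$ has a rational section, or there are $D,E\in\NS(S)$ with $D^2\equiv0\pmod 4$ and $D\cdot E$ odd.
\end{introthm}

\subsubsection{Birational maps from Fourier--Mukai transforms}

In $73$ of the $74$ families, the base has a ruling, which pulls back to a genus one fibration on $S$. A genus one curve $C$ over $k=\bC(t)$, a line bundle $L$ of degree two on $C$ and a class $\alpha\in\Br(C)_2$ determine a quadric surface bundle $X(C,L,\alpha)$ over $\bP^1_k$. Our main geometric result is that relative Fourier--Mukai transforms preserve its birational type.

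\begin{introthm}[=Theorem \ref{thm: swap}]\label{intro: swap}
Let $\alpha\neq0$. Let $C'$ be a moduli space of $\alpha$-twisted line bundles of fixed degree on $C$, and let $\alpha'\in\Br(C')$ be the obstruction to a universal family. For every line bundle $L'$ of degree two on $C'$, the threefolds $X(C,L,\alpha)$ and $X(C',L',\alpha')$ are birational over $k$.
\end{introthm}

The freedom to choose $L'$ is what makes Theorem \ref{intro: swap} useful. Under condition (4), it lets us pass to a bundle over $\bP^1\times\bP^1$ which is rational over the \emph{other} factor.

\subsubsection{A converse to Huybrechts' conjecture}

Huybrechts' conjecture, whose analogue for Verra fourfolds is discussed in \cite{JMM}, predicts that Fourier--Mukai partners are birational. We prove the opposite implication for irrational bundles.

\begin{introthm}[=Theorem \ref{thm: birational torelli}]\label{intro: torelli}
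Let $X$ and $X'$ be birational quadric surface bundles of K3 type, with associated twisted K3 surfaces $(S,\alpha)$ and $(S',\alpha')$. Then either both are rational, or $\Db(S,\alpha)\simeq\Db(S',\alpha')$.
\end{introthm}

As a consequence, wherever the Verra involution of \cite{JMM} is defined and non-trivial, it accounts for all birational equivalences with cubic fourfolds containing a plane (Corollary \ref{cor: involution}). We also show that $T(V)$ determines $\cA_V$ for every Verra fourfold, which answers \cite[Question 7.3(1)]{JMM}.

\subsection{Relation to earlier work}

The substance of this paper is the implication (4)$\Rightarrow$(1). The implication (1)$\Rightarrow$(3) and Theorem \ref{intro: torelli} rest on the Gromov--Witten invariant of \cite{OAI}, in the form proved by Gu\'er\'e \cite{Gue}, and on a theorem of Morrison \cite{Mor}. To apply these we compute the transcendental lattice of $X$. We do not use the part of \cite{OAI} that concerns the Sarkisov program.

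For double planes we follow Singh \cite{Sin}, who uses two constructions: nets of quadrics \cite{KS,BKK}, and the second projection of a Verra fourfold. The possibility that the second Brauer class vanishes while the first does not appears in \cite[\S5.2]{JMM}. We add the observation that every suitable lift of $\alpha$ is realised by a Verra fourfold, in any Picard rank.

The treatment of the other $73$ families is new, as far as we know. It compares spaces of Hecke modifications, in the spirit of King and Schofield \cite{KiSc}. The description of quadric surface bundles by rank two bundles on the discriminant cover is that of Hassett and Tschinkel \cite{HT}.

We prove nothing about stable rationality, which remains open for very general Verra and cubic fourfolds.

\subsection*{Conventions} Outside Section \ref{sec: genus one} we work over $\bC$. K3 surfaces are projective, and Brauer groups are written additively.

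\section{Preliminaries}

\subsection{Lattices}

We write $A_N$ for the discriminant group of a lattice $N$, and $\ell_p(N)$ for the minimal number of generators of its $p$-part. The hyperbolic plane is denoted by $U$. If $T$ is a Hodge lattice of weight two, then $T^-(-1)$ is its Tate twist with the form multiplied by $-1$.

\begin{lemma}[{\cite[Corollaries 1.6.2 and 1.9.4, Theorem 1.14.2]{Nik80}}]\label{lem: nikulin}
Let $T$ be a primitive non-degenerate sublattice of an even unimodular lattice $\Lambda$, and let $N=T^\perp$.
\begin{enumerate}
\item The genus of $N$ depends only on $T$ and on the signature of $\Lambda$.
\item Assume that $N$ is indefinite of rank at least $3$ and that $\ell_p(N)\leq\rk N-2$ for all odd $p$. If $\ell_2(N)=\rk N$, assume also that $U(2)$ is an orthogonal summand of $N$. Then any two primitive embeddings of $T$ in $\Lambda$ differ by an isometry of $\Lambda$.
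\end{enumerate}
\end{lemma}

For an even lattice $N$, the space $N/2N$ carries the quadratic form $q(x)=x^2/2 \bmod 2$. A \emph{hyperbolic pair} in a quadratic space over $\bF_2$ is a pair $x,y$ with $q(x)=q(y)=0$ and $x\cdot y=1$. If $q(x)=0$ and $x\cdot y=1$, then $x$ and $y+q(y)x$ form such a pair. The \emph{radical} always means the radical of the bilinear form.

\begin{lemma}\label{lem: F2}
Let $W$ be a quadratic space over $\bF_2$ with radical $R$. Then $W$ has no hyperbolic pair if and only if either $W=R$, or $q|_R=0$ and $W/R$ is an anisotropic plane.
\end{lemma}
\begin{proof}
There is a hyperbolic pair if and only if $q$ has a zero outside $R$. If $W\neq R$ and $q|_R\neq0$, then every coset of $R$ contains a zero of $q$. If $q|_R=0$, then $q$ descends to the non-degenerate space $W/R$. This space has even dimension, and it is isotropic if its dimension exceeds $2$.
\end{proof}

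\subsection{Twisted K3 surfaces}

Let $S$ be a K3 surface. The Kummer sequence gives
\[
0\to\NS(S)/2\NS(S)\to H^2(S,\bF_2)\to\Br(S)_2\to0,
\]
and the lifts of $\alpha\in\Br(S)_2$ are the classes $b\in H^2(S,\bZ)$ mapping to $\alpha$. We have
\[
T(S,\alpha)=\{\,t\in T(S)\mid t\cdot b\text{ is even}\,\}.
\]
We denote by $W(\alpha)\subset H^2(S,\bF_2)$ the preimage of $\{0,\alpha\}$, with the quadratic form $q$.

The twisted Mukai lattice $\widetilde H(S,b/2,\bZ)$ is $H^*(S,\bZ)$ with the form $(r,c,s)^2=c^2-2rs$ and the period $(0,\omega,\omega\cdot b/2)$, where $\omega$ spans $H^{2,0}(S)$; see \cite{HS05}. If $\alpha\neq0$, its algebraic part is
\begin{equation}\label{eq: N}
N(S,\alpha)=\{\,(2m,\,mb+D,\,s)\mid m,s\in\bZ,\ D\in\NS(S)\,\}.
\end{equation}
The orthogonal complement of $N(S,\alpha)$ is identified with $T(S,\alpha)$ by $t\mapsto(0,t,t\cdot b/2)$.

An equivalence of twisted derived categories induces a Hodge isometry of twisted Mukai lattices \cite{HS05,CS}. Conversely, an orientation-preserving Hodge isometry is induced by an equivalence \cite[Theorem 0.1]{HS06}.

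A smooth conic bundle $P\to S$ has a \emph{class} in $H^2(S,\bF_2)$, given by the boundary map $H^1(S,\mathrm{PGL}_2)\to H^2(S,\mu_2)$. Topologically $P$ is the projectivisation of a rank two bundle, and its class is the first Chern class of that bundle modulo $2$.

\begin{lemma}\label{lem: conic bundles}
Let $b$ be a lift of a non-zero class $\alpha\in\Br(S)_2$. There is a smooth conic bundle $P\to S$ of class $b \bmod 2$. It extends, \'etale locally on the base, to any smooth projective family of K3 surfaces containing $S$.
\end{lemma}
\begin{proof}
By \cite{dJ}, the class $\alpha$ has index two, so there is a locally free $\alpha$-twisted sheaf $E$ of rank two. The class of $\bP(E)$ differs from $b$ by an element of $\NS(S)/2\NS(S)$, which we represent by a smooth curve $\Gamma$. By Tsen's theorem $E|_\Gamma$ has a locally free quotient of rank one. Replacing $E$ by the kernel of the map to this quotient changes the class of $\bP(E)$ by $[\Gamma]$.

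The generic fibre of $\mathcal{E}nd(E)$ is a division algebra, so $E$ is simple. Serre duality gives $H^2(S,\mathcal{E}nd_0(E))=0$. Hence the stack of $\mathrm{PGL}_2$-torsors on the fibres of the family is smooth over the base at $\bP(E)$.
\end{proof}

\subsection{Quadric surface bundles of K3 type}

Let $Q$ be a smooth quadric surface over a field $K$ of characteristic zero, whose discriminant defines a quadratic field extension $K'/K$. The lines on $Q$ are parametrised by a conic over $K'$. Its Brauer class is the \emph{Clifford class} of $Q$, and $Q$ is the Weil restriction of this conic from $K'$ to $K$ \cite[\S15.B]{KMRT}. Thus $Q$ is determined by $K'/K$ and the Clifford class, and it has a $K$-point if and only if this class vanishes.

\begin{definition}
A quadric surface bundle over a rational surface with function field $K$ is \emph{of K3 type} if the discriminant extension of its generic fibre is the function field of a K3 surface $S$, and the Clifford class $\alpha$ lies in $\Br(S)\subset\Br(\bC(S))$. We call $(S,\alpha)$ the \emph{associated twisted K3 surface}.
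\end{definition}

The Galois involution of $\bC(S)/K$ is a regular involution $\iota$ of $S$. Since $K$ is rational, $\iota$ is non-symplectic. It therefore acts as $-1$ on $T(S)$, its fixed locus is a smooth curve, and $B=S/\iota$ is a smooth rational surface.

Conversely, let $\iota$ be any involution with rational quotient $B$, and let $\alpha\in\Br(S)_2$. The corestriction of $\alpha$ lies in $\Br(B)=0$. So the Weil restriction of the conic with class $\alpha$ is a quadric surface over $\bC(B)$, and it defines a bundle of K3 type.

The branch curve of $S\to B$ belongs to $|-2K_B|$. There are two cases.
\begin{itemize}
\item \emph{Double planes.} We have $B=\bP^2$, and the branch curve is a smooth sextic. We write $H$ for the pullback of a line.
\item \emph{The elliptic case.} There is a morphism $B\to\bP^1$ with generic fibre $\bP^1_k$, where $k=\bC(t)$. The generic fibre $C$ of $S\to\bP^1$ is a double cover of $\bP^1_k$ of genus one. We write $F$ for the class of a fibre. The pullback $D_0$ of a section of $B\to\bP^1$ satisfies $D_0\cdot F=2$.
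\end{itemize}

\begin{example}\label{ex: sextics}
Let $Z\to\bP^2$ be a flat quadric surface bundle with smooth total space and sextic discriminant. This includes both projections of any smooth Verra fourfold, and the projection of any smooth cubic fourfold from a plane in it.

At a point where the quadric has corank $c$, the two partial derivatives of the quadratic form restrict to quadrics on the vertex $\bP^{c-1}$. They have no common zero, since $Z$ is smooth. Hence $c\leq2$, and the sextic is smooth at the point if $c=1$ and has a node if $c=2$. So the minimal resolution $S$ of the double plane is a K3 surface.

The Clifford class is unramified away from the exceptional curves. These are disjoint and simply connected, so by purity it is unramified everywhere. Thus $Z$ is of K3 type. Its Kuznetsov component is equivalent to $\Db(S,\alpha)$, by \cite{Kuz08,Kuz10} if the sextic is smooth and by \cite{Xie} in general.
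\end{example}

\subsection{Transcendental lattices and birational maps}

For a smooth projective variety $Y$ of dimension $2$ or $4$, let $T(Y)$ be the orthogonal complement of the Hodge classes in the middle integral cohomology modulo torsion. If $Y'$ is the blow-up of a fourfold $Y$ in a smooth connected centre $Z$, then
\begin{equation}\label{eq: blowup}
T(Y')=T(Y)\oplus T(Z)^-(-1),
\end{equation}
where we put $T(Z)=0$ if $\dim Z<2$. The following theorem is our only input from Gromov--Witten theory.

\begin{theorem}[{\cite[Lemma 9 and Corollary 19]{Gue}, \cite[Theorem 3.3]{OAI}}]\label{thm: guere}
To each smooth projective fourfold $Y$ with $h^{2,0}(Y)=0$ one can attach a subalgebra $G_Y\subset\End(T(Y)_\bC)$ such that, for every blow-up as above,
\[
G_{Y'}=G_Y\times\bC\cdot\mathrm{id}_{T(Z)}
\]
with respect to the decomposition \eqref{eq: blowup}.
\end{theorem}

We use it in the following form; compare \cite[Proposition 25]{Gue}.

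\begin{corollary}\label{cor: persistence}
Let $X$ be a smooth projective fourfold with $h^{2,0}(X)=0$ such that $T(X)_\bQ$ is a non-zero irreducible Hodge structure. Assume that $T(X)$ is not Hodge isometric to $T(\Sigma)^-(-1)$ for any smooth projective surface $\Sigma$. Then $T(X)$ is an orthogonal summand of the Hodge lattice $T(Y)$, for every smooth projective $Y$ birational to $X$.
\end{corollary}
\begin{proof}
We follow a weak factorisation \cite{AKMW} starting at $X$. We claim that each fourfold $Y$ in it has a decomposition
\[
T(Y)=T(X)\oplus T_1\oplus\dots\oplus T_m\qquad\text{with}\qquad G_Y=G_X\times\bC^m.
\]
This is clearly preserved by blowing up. Suppose that we blow down $Y$, with centre $Z$ and $T(Z)\neq0$. The projector onto $T(Z)$ spans a one-dimensional ideal of $G_Y$. So it is either the projector onto some $T_i$, or an element of $G_X$.

In the first case, the blow-down removes $T_i$ and the claim is preserved. In the second case, $T(Z)^-(-1)$ is a primitive Hodge sublattice of $T(X)$. It then equals $T(X)$ by irreducibility, contrary to the assumption.
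\end{proof}

\section{Fine lifts of Brauer classes}

In this section $(S,\alpha)$ is the twisted K3 surface associated with a bundle of K3 type. We prove that conditions (2), (3) and (4) of Theorem \ref{intro: main} are equivalent. We begin with a derived Torelli theorem, which extends \cite[Theorem 7.1]{JMM} by the same method.

\begin{proposition}\label{prop: derived torelli}
Let $(S',\alpha')$ be any twisted K3 surface. Then $\Db(S,\alpha)\simeq\Db(S',\alpha')$ if and only if there is a Hodge isometry $T(S,\alpha)\simeq T(S',\alpha')$.
\end{proposition}
\begin{proof}
Only the ``if'' direction needs proof. We first check the hypotheses of Lemma \ref{lem: nikulin}(2) for $N=N(S,\alpha)$. They hold if $\alpha=0$, because then $N$ contains $U$. Let $\alpha\neq0$. The vectors $(0,0,1)$ and $(2,b,0)$ span a lattice of determinant $-4$, which gives the condition at odd primes.

Suppose that $\ell_2(N)=\rk N$, so that all products in $N$ are even. Then any sublattice isometric to $U(2)$ is an orthogonal summand. If some lift has $b^2\equiv0\pmod4$, then $(0,0,1)$ and $(2,b,b^2/4)$ span such a sublattice. Otherwise $q(b)=q(b+D)=1$ for all $D\in\NS(S)$, and so $D^2\equiv0\pmod 4$ for all $D$. This excludes double planes. In the elliptic case, $F$ and $D_0$ then span $U(2)$.

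Hence the given isometry extends to a Hodge isometry of twisted Mukai lattices. Changing the sign on $H^2(S,\bZ)$ and then multiplying by $\exp(b)$ is an orientation-reversing Hodge isometry of $\widetilde H(S,b/2,\bZ)$. So we may assume that the extension preserves orientations, and we conclude by \cite[Theorem 0.1]{HS06}.
\end{proof}

\begin{definition}
A lift $b$ of $\alpha$ is \emph{fine} if $b^2\equiv0\pmod4$ and $b\cdot D$ is odd for some $D\in\NS(S)$.
\end{definition}

\begin{proposition}\label{prop: fine}
Let $\alpha\neq0$. The following are equivalent.
\begin{enumerate}
\item[(a)] There is a K3 surface $S'$ and a Hodge isometry $T(S,\alpha)\simeq T(S')$.
\item[(b)] The space $W(\alpha)$ contains a hyperbolic pair.
\item[(c)] The class $\alpha$ has a fine lift.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (a). By Lemma \ref{lem: nikulin}(1), the lattice $N=N(S,\alpha)$ is in the genus of $U\oplus\NS(S')$. So $N/2N$ contains a hyperbolic pair. The map $N/2N\to W(\alpha)$ sending $(2m,mb+D,s)$ to $mb+D$ preserves $q$. This gives (b).

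Assume (b), and let $x,y$ be a hyperbolic pair. Suppose that one of them, say $x$, maps to $\alpha$. One of $y$ and $x+y$ is a divisor class modulo $2$, and both have product $1$ with $x$. So $x$ is the reduction of a fine lift. Now suppose that $x$ and $y$ are both divisor classes modulo $2$. Adding a combination of them to a lift, we find $z\in W(\alpha)$ which maps to $\alpha$ and is orthogonal to $x$ and $y$. Then $z+x+q(z)y$ is the reduction of a fine lift. This gives (c).

Assume (c), and let $b$ be a fine lift. The vector $w=(2,b,b^2/4)\in N$ is isotropic. It has product $-2$ with $(0,0,1)$ and odd product with some $(0,D,0)$. So it lies in a sublattice $U\subset N$. Thus $T(S,\alpha)$ is a primitive sublattice of $U^\perp$, which is the K3 lattice. Surjectivity of the period map gives (a).
\end{proof}

\section{Cohomology of quadric surface bundles of K3 type}

\subsection{A smooth model}\label{sec: model}

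Fix $(S,\iota,\alpha)$ and a smooth conic bundle $\pi\colon P\to S$ whose class is the reduction of a lift $b$ of $\alpha$. Put
\[
Y=\{\,(p_1,p_2)\in P\times P\mid \pi(p_2)=\iota(\pi(p_1))\,\}.
\]
We regard $Y$ as a $\bP^1\times\bP^1$-fibration over $S$ through $\pi(p_1)$. Let $\sigma$ be the involution exchanging $p_1$ and $p_2$. Its fixed locus $\Delta$ is the restriction of $P$ to the fixed curve of $\iota$, a disjoint union of ruled surfaces.

Let $\widetilde Y$ be the blow-up of $Y$ in $\Delta$, with exceptional divisor $R$, and let
\[
g\colon\widetilde Y\to X_P\coloneqq\widetilde Y/\sigma.
\]
Then $X_P$ is a smooth projective fourfold and $g$ is a double cover ramified along $R$. The generic fibre of $X_P\to B$ is the Weil restriction of the generic fibre of $\pi$. So $X_P$ is birational over $B$ to every quadric surface bundle with data $(S,\iota,\alpha)$. It is rationally connected, and all its fibres over $B$ are unions of rational surfaces.

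\subsection{The transcendental lattice}

For bundles over $\bP^2$ with smooth discriminant, the next result follows from the work of Laszlo \cite{Las}.

\begin{proposition}\label{prop: T}
There is a Hodge isometry $T(X_P)\simeq T(S,\alpha)^-(-1)$.
\end{proposition}
\begin{proof}
Let $\zeta=-K_{P/S}/2\in H^2(P,\bQ)$. Then $\zeta^2$ is pulled back from $S$. The class $\xi=\zeta+b/2$ is integral and has degree one on the fibres. Pulling back along the two projections gives classes $\zeta_i,\xi_i$ on $Y$, with
\[
\xi_1=\zeta_1+b/2,\qquad \xi_2=\zeta_2+\iota^*b/2.
\]
The classes $1,\xi_1,\xi_2,\xi_1\xi_2$ form a basis of $H^*(Y,\bZ)$ over $H^*(S,\bZ)$.

Since $H^2(\Delta,\bQ)$ is algebraic, we have $T(\widetilde Y)_\bQ=T(S)_\bQ\zeta_1\oplus T(S)_\bQ\zeta_2$. The involution $\sigma$ exchanges $\zeta_1$ and $\zeta_2$ and acts as $-1$ on $T(S)$. So there is an isomorphism of Hodge structures
\[
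\lambda\colon T(S)_\bQ(-1)\to T(X_P)_\bQ,\qquad g^*\lambda(t)=t(\zeta_1-\zeta_2).
\]
It satisfies $\lambda(t)^2=\frac12\int_Yt^2(\zeta_1-\zeta_2)^2=-t^2$. It remains to show that $\lambda(t)$ is integral exactly when $t\in T(S,\alpha)$.

If $t\in T(S,\alpha)$, then $t\zeta_1=t\xi_1-tb/2$ is integral, and so is $\lambda(t)=g_*(t\zeta_1)$.

Conversely, let $\lambda(t)$ be integral. The coefficient of $\xi_1$ in $g^*\lambda(t)$ is $t$, so $t\in T(S)$. Let $e$ be the pushforward to $X_P$, in topological K-theory, of the line bundle with first Chern class $\xi_1$. The relative Todd class of $g$ is $(1+\exp(-R))/2$. Also $R(\xi_1-\xi_2)=0$, because $\sigma$ fixes $R$ pointwise. The differentiable Riemann--Roch theorem gives
\[
g^*\mathrm{ch}(e)=\tfrac12\bigl(\exp\xi_1+\exp\xi_2\bigr)\bigl(1+\exp(-R)\bigr)=\exp\xi_1+\exp(\xi_2-R).
\]
Hence $g^*c_2(e)=\xi_1(\xi_2-R)$. Classes in $H^6(Y,\bQ)$ restrict to zero on $R$, so
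\[
\lambda(t)\cdot c_2(e)=\frac12\int_Yt(\zeta_1-\zeta_2)\xi_1\xi_2=\frac12\Bigl(\frac{t\cdot b}{2}-\frac{t\cdot\iota^*b}{2}\Bigr)=\frac{t\cdot b}{2}.
\]
The left-hand side is an integer. Therefore $t\in T(S,\alpha)$.
\end{proof}

\begin{corollary}\label{cor: T flat}
For $Z\to\bP^2$ as in Example \ref{ex: sextics}, there is a Hodge isometry $T(Z)\simeq T(S,\alpha)^-(-1)$.
\end{corollary}
\begin{proof}
The fourfolds $Z_1=Z$ and $Z_2=X_P$ are isomorphic over a dense open subset of $\bP^2$. Choose a smooth projective $Z'$ with birational morphisms $p_i\colon Z'\to Z_i$ that are isomorphisms over this open set. Let $D$ be a resolution of a component of the boundary of $Z'$.

We claim that $p_i^*T(Z_i)$ restricts to zero in $H^4(D,\bQ)$. It suffices to check this on classes of type $(3,1)$, and this is clear if $\dim p_i(D)\leq2$. Otherwise $D$ is birational to a fibration in rational surfaces over a curve, and then $h^{3,1}(D)=h^{2,0}(D)=0$.

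The kernel of $p_{2*}$ on $H^4(Z',\bQ)$ is supported on the boundary, so it lies in the span of the Gysin images of such $D$. It is therefore orthogonal to $p_1^*T(Z_1)$. This gives $p_1^*T(Z_1)_\bQ\subset p_2^*T(Z_2)_\bQ$, and by symmetry we have equality. Both lattices $p_i^*T(Z_i)$ are primitive, because $p_{i*}p_i^*=\mathrm{id}$. Hence they coincide.
\end{proof}

\subsection{The obstruction to rationality}

We include a short proof of the following theorem of Morrison.

\begin{lemma}[\cite{Mor}]\label{lem: morrison}
If $\Sigma$ is a smooth projective surface with $p_g(\Sigma)=1$, then $T(\Sigma)$ is Hodge isometric to the transcendental lattice of a K3 surface.
\end{lemma}
\begin{proof}
We may assume that $\Sigma$ is minimal. Noether's formula gives $b_2=22-8h^{1,0}-K_\Sigma^2\leq22$. The lattice $T=T(\Sigma)$ is even, being orthogonal to the characteristic class $K_\Sigma$. Adding copies of $\langle-1\rangle$ to $H^2(\Sigma,\bZ)/\mathrm{tors}$, we embed $T$ primitively in a unimodular lattice $\Lambda$ of signature $(3,19)$.

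Suppose that $\Lambda$ is odd, and let $\Lambda_0\supset T$ be its even sublattice. Since $3-19$ is divisible by $8$, we have $A_{\Lambda_0}\simeq(\bZ/2\bZ)^2$, and the two other index two overlattices $\Lambda_1,\Lambda_2$ of $\Lambda_0$ are even and unimodular. If $T$ were primitive in neither, there would be $x_i\in(\Lambda_i\setminus\Lambda_0)\cap T_\bQ$ for $i=1,2$. Then $x_1+x_2$ would lie in $(\Lambda\setminus\Lambda_0)\cap T_\bQ$, which is empty.

In all cases, then, $T$ embeds primitively in the K3 lattice. We conclude by surjectivity of the period map.
\end{proof}

\begin{proposition}\label{prop: obstruction}
Assume that $T(S,\alpha)$ is not Hodge isometric to the transcendental lattice of a K3 surface. Then $T(S,\alpha)^-(-1)$ is an orthogonal summand of $T(Y)$ for every smooth projective $Y$ birational to $X_P$. In particular, $X_P$ is irrational.
\end{proposition}
\begin{proof}
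The Hodge structure $T(S)_\bQ$ is irreducible, and a surface with transcendental lattice $T(S,\alpha)$ would have $p_g=1$. Now combine Proposition \ref{prop: T}, Lemma \ref{lem: morrison} and Corollary \ref{cor: persistence}, and note that $T(\bP^4)=0$.
\end{proof}

\section{Quadric surface bundles attached to genus one curves}\label{sec: genus one}

In this section $k$ is a field of characteristic zero whose finite extensions all have trivial Brauer group, such as $\bC(t)$. Let $C$ be a smooth projective curve of genus one over $k$, and let $L$ be a line bundle of degree two on $C$. It defines a double cover $C\to\bP^1_k$ whose fibres are the divisors in $|L|$.

Let $\alpha\in\Br(C)_2$ be the class of a conic over $k(C)$. We denote by $X(C,L,\alpha)$ any threefold over $\bP^1_k$ whose generic fibre is the Weil restriction of this conic. It is well defined up to birational equivalence over $k$.

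\subsection{Hecke modifications}

Assume that $\alpha\neq0$, and fix a $\mu_2$-gerbe on $C$ representing $\alpha$. Twisted sheaves are taken with respect to this gerbe. The determinant of a twisted bundle of rank two is then an ordinary line bundle. Over $\bar k$ there are twisted line bundles, and tensoring with one identifies twisted sheaves with ordinary sheaves. Semistability, differences of slopes, and the parity of the degree of a rank two bundle do not depend on this choice. We call a twisted bundle of rank two \emph{odd} if this degree is odd.

\begin{lemma}\label{lem: semistable}
Every twisted bundle $E$ of rank two on $C$ is geometrically semistable.
\end{lemma}
\begin{proof}
Otherwise the ruled surface $\bP(E)_{\bar k}$ has a section of negative self-intersection. This section is unique, so it is defined over $k$. Then $\alpha=0$.
\end{proof}

For such an $E$, let $Z(E)$ be the variety of subsheaves $E'\subset E$ such that $E/E'$ has length two and is supported on a reduced divisor in $|L|$. A point of $Z(E)$ consists of such a divisor and a point of $\bP(E)$ above each of its two points. So $Z(E)$ is the Weil restriction of $\bP(E)$ along the \'etale part of $C\to\bP^1_k$. In particular it is a geometrically integral threefold, birational to $X(C,L,\alpha)$. Every $E'\in Z(E)$ satisfies $\det E'\simeq\det E\otimes L^{-1}$.

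The variety $Z(E)$ has a $k$-point. Indeed, there is a reduced divisor in $|L|$ defined over $k$, and every conic over a finite extension of $k$ has a point.

\begin{proposition}\label{prop: odd}
If there is an odd twisted bundle $E$ of rank two on $C$, then $X(C,L,\alpha)$ is rational over $k$.
\end{proposition}
\begin{proof}
Choose a $k$-point $E_0\subset E$ of $Z(E)$. The bundle $E_0$ is odd, so it is geometrically stable by Lemma \ref{lem: semistable}. Let $\Omega\subset\bP(\Hom(E_0,E))$ be the open set of injective maps whose determinant has reduced zero divisor. It is non-empty, and the zero divisor always lies in $|L|$. Taking the image defines a morphism $\Omega\to Z(E)$ over $k$.

This morphism is injective on geometric points, because $E_0$ is geometrically simple. Stability is an open condition, so a general geometric point $E'\in Z(E)$ is stable. By Atiyah's classification \cite{Ati}, a stable bundle of rank two and odd degree on $C_{\bar k}$ is determined by its determinant. Hence $E'\simeq E_0$, and $E'$ lies in the image of $\Omega$. So $\Omega\to Z(E)$ is injective and dominant, and therefore birational.
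\end{proof}

\subsection{Changing the curve}

Let $C'$ be the moduli space of twisted line bundles on $C$ of some fixed degree. It is a torsor under the Jacobian of $C$. The moduli stack is a $\mathbf{G}_m$-gerbe over $C'$, and we write $\alpha'\in\Br(C')$ for its class.

\begin{theorem}\label{thm: swap}
Let $L'$ be any line bundle of degree two on $C'$. Then $\alpha'$ is the class of a smooth conic bundle over $C'$, and $X(C,L,\alpha)$ is birational to $X(C',L',\alpha')$ over $k$.
\end{theorem}
\begin{proof}
We realise both threefolds as spaces of subsheaves of one bundle $E$.

Choose a reduced divisor in $|L'|$ defined over $k$. The class $\alpha'$ vanishes on it, so it carries a family of twisted line bundles. Pushing this family forward to $C$ gives a twisted bundle $E_0$ of rank two. Over $\bar k$, it is the sum of the two line bundles parametrised by the divisor. By Abel's theorem, for $M_1,M_2\in C'(\bar k)$ we have
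\begin{equation}\label{eq: abel}
[M_1]+[M_2]\in|L'|\iff M_1\otimes M_2\simeq\det E_0.
\end{equation}
Dualising a $k$-point of $Z(E_0^\vee)$, we obtain a twisted bundle $E\supset E_0$ on $C$ with $E_0\in Z(E)$. By Lemma \ref{lem: semistable}, it is geometrically semistable. Its slope exceeds the degree of any $M\in C'(\bar k)$ by one. Hence
\[
\Ext^1(M,E)=0,\qquad\dim\Hom(M,E)=2.
\]

The spaces $\Hom(M,E)$ thus form a rank two bundle on the moduli stack, on which the automorphisms of $M$ act with weight $-1$. Its projectivisation is a smooth conic bundle $P'\to C'$ with Brauer class $-\alpha'=\alpha'$.

Let $Z'$ be the Weil restriction of $P'$ over the reduced divisors of $|L'|$. It is a geometrically integral threefold, birational to $X(C',L',\alpha')$. A geometric point of $Z'$ is an unordered pair of non-zero maps $s_i\colon M_i\to E$, each taken up to a scalar, where $M_1\not\simeq M_2$ satisfy \eqref{eq: abel}.

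Let $\Omega\subset Z'$ be the open set on which
\[
(s_1,s_2)\colon M_1\oplus M_2\to E
\]
is injective and has determinant with reduced zero divisor. It contains the point given by $E_0\subset E$, so it is non-empty. By \eqref{eq: abel}, the zero divisor lies in $|L|$. Taking the image therefore defines a morphism $\Omega\to Z(E)$ over $k$.

The line bundles $M_1$ and $M_2$ have the same degree and are not isomorphic. So they are the only line subbundles of $M_1\oplus M_2$ of that degree, and the image of $(s_1,s_2)$ determines the point of $\Omega$. Thus $\Omega\to Z(E)$ is injective. Both sides are geometrically integral threefolds, so it is birational.
\end{proof}

\begin{remark}
Neither result uses a K3 surface. They apply to any quadric surface bundle over a ruled surface whose discriminant meets a general fibre transversally in four points.
\end{remark}

\section{The elliptic case}

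Throughout this section, all Brauer classes on K3 surfaces are of order two.

\begin{definition}
A class $D\in\NS(S)$ is \emph{$\alpha$-even} if its reduction lies in the radical of $W(\alpha)$. Otherwise it is \emph{$\alpha$-odd}.
\end{definition}

By \eqref{eq: N}, for any $s\in\bZ$ the class $D$ is $\alpha$-even if and only if $(0,D,s)$ has even product with all of $N(S,\alpha)$.

\subsection{Odd pencils}

\begin{lemma}\label{lem: odd pencil}
Let $S\to\bP^1$ be a genus one fibration with generic fibre $C$ and $\alpha$-odd fibre class $F$. For any line bundle $L$ of degree two on $C$, the threefold $X(C,L,\alpha)$ is rational over $\bC(t)$.
\end{lemma}
\begin{proof}
The lifts of $\alpha$ span $W(\alpha)$, so there is a lift $b$ with $b\cdot F$ odd. Let $P\to S$ be a conic bundle of class $b$, as in Lemma \ref{lem: conic bundles}. On a smooth fibre, it is the projectivisation of a bundle of odd degree. Hence $P|_C$ is the projectivisation of an odd twisted bundle. We have $\alpha|_C\neq0$, since $\Br(S)$ injects into $\Br(\bC(S))$. Now apply Proposition \ref{prop: odd}.
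\end{proof}

If the given pencil is even, we look for a second one which is odd.

\begin{lemma}\label{lem: second pencil}
Let $S\to\bP^1$ be a genus one fibration with generic fibre $C$ and $\alpha$-even fibre class $F$. Suppose that there is an $\alpha$-odd class $G\in\NS(S)$ with $G^2=0$ and $F\cdot G=2$. Then there is a line bundle $L$ of degree two on $C$ such that the function field of $X(C,L,\alpha)$ is rational over $\bC$.
\end{lemma}
\begin{proof}
We first make $G$ nef. Since $F\cdot G>0$, the class $G$ lies in the closure of the positive cone. Suppose that $G\cdot R<0$ for a $(-2)$-curve $R$, and let $G_1=G+(G\cdot R)R$. Reflection in $R$ preserves the positive cone and the space $W(\alpha)$. So $G_1$ is isotropic and $\alpha$-odd, and
\[
0\leq F\cdot G_1=2+(G\cdot R)(F\cdot R).
\]
The number $F\cdot R$ is even and non-negative, so $F\cdot G_1$ is $0$ or $2$. If it were $0$, the Hodge index theorem would make $G_1$ a multiple of $F$, and $G_1$ would be $\alpha$-even. Hence $G_1$ satisfies the hypotheses of the lemma. Its degree with respect to an ample class is positive and smaller than that of $G$. After finitely many steps we may therefore assume that $G$ is nef.

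The class $G$ is primitive, since $F\cdot G=2$ and $G$ is $\alpha$-odd. So it defines a second genus one fibration. The two fibrations give a morphism $S\to\bP^1\times\bP^1$ of degree two. Let $X$ be the quadric surface bundle over $\bP^1\times\bP^1$ defined by this cover and by $\alpha$.

Over the first factor, the generic fibre of $X$ is $X(C,L,\alpha)$ with $L=\cO_S(G)|_C$. Over the second factor, the generic fibre is rational by Lemma \ref{lem: odd pencil} applied to $|G|$. Hence $X$ is rational.
\end{proof}

\subsection{Passing to a Fourier--Mukai partner}

A fine lift need not give a class $G$ on $S$ itself. It does give an isotropic Mukai vector of rank two, and we choose a Fourier--Mukai partner on which this vector has rank zero.

\begin{proposition}\label{prop: elliptic}
Let $X$ be a quadric surface bundle of K3 type in the elliptic case. If $\alpha\neq0$ has a fine lift, then $X$ is rational.
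\end{proposition}
\begin{proof}
The generic fibre of $X$ over $\bP^1$ is $X(C,L,\alpha)$, where $L$ is the pullback of $\cO(1)$ from $\bP^1_k$. By Lemma \ref{lem: odd pencil}, we may assume that $F$ is $\alpha$-even.

Let $b$ be a fine lift, and write $N=N(S,\alpha)$. The Mukai vectors of twisted sheaves on a smooth fibre span the primitive sublattice
\[
\Pi=\{\,(0,mF,s)\mid m,s\in\bZ\,\}\subset N.
\]
Since $F$ is $\alpha$-even, we have $\Pi\cdot N\subset2\bZ$. Consider the isotropic vectors
\[
w=(2,\,b,\,b^2/4)\in N,\qquad v=(0,\,F,\,b\cdot F/2)\in\Pi.
\]
They satisfy
\begin{equation}\label{eq: w}
w\cdot v=0,\qquad w\cdot\Pi=2\bZ,\qquad w\cdot N=\bZ.
\end{equation}

Let $S'$ be the moduli space of stable twisted sheaves on $S$ with Mukai vector $v$. Here stability is defined by a generic polarisation and by a locally free twisted sheaf whose Mukai vector is not orthogonal to $v$. As $v$ is primitive and isotropic, $S'$ is a K3 surface, and the twisted universal sheaf induces an equivalence
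\[
\Db(S',\alpha')\simeq\Db(S,\alpha),
\]
where $\alpha'$ is, up to sign, the obstruction to a universal family; see \cite{Yos} and \cite[\S6 and Lemma 7.2]{BM}. Let $\varphi\colon N(S',\alpha')\to N$ be the induced isometry. It sends $(0,0,1)$ to $v$. The order of $\alpha'$ is the divisibility of $v$ in $N$. This is $2$, because $v\in\Pi$ and $v\cdot(0,D_0,0)=2$.

Taking supports defines a genus one fibration $S'\to\bP^1$, with fibre class $F'$. Its generic fibre $C'$ is a moduli space of twisted line bundles of fixed degree on $C$, and $\alpha'|_{C'}$ is the class in Theorem \ref{thm: swap}. The universal sheaf is supported on $S'\times_{\bP^1}S$. So $\varphi$ maps the lattice $\Pi'=\{(0,mF',s)\}$ into $\Pi$. Both lattices are primitive of rank two, and hence $\varphi(\Pi')=\Pi$.

We now read off the three conditions \eqref{eq: w} on $S'$. The first gives $\varphi^{-1}(w)=(0,G,s)$ with $G\in\NS(S')$, and $G^2=w^2=0$. The second gives $F'\cdot G=\pm2$. The third shows that $G$ is $\alpha'$-odd. Moreover $F'$ is $\alpha'$-even, since $\Pi\cdot N\subset2\bZ$.

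Thus Lemma \ref{lem: second pencil} applies to $(S',\alpha')$ and $\pm G$. It gives a line bundle $L'$ of degree two on $C'$ such that the function field of $X(C',L',\alpha')$ is rational over $\bC$. By Theorem \ref{thm: swap}, this field is isomorphic to the function field of $X(C,L,\alpha)$, which is $\bC(X)$.
\end{proof}

\section{Double planes}

In this section $S\to\bP^2$ is branched in a smooth sextic $\Gamma$. There are two constructions, depending on the parity of $b\cdot H$ for a fine lift $b$. For cubic fourfolds both are used in \cite[\S3]{Sin}.

\subsection{Nets of quadrics}

\begin{proposition}\label{prop: nets}
If $\alpha\neq0$ has a lift $b$ with $b^2\equiv0\pmod4$ and $b\cdot H$ odd, then the associated quadric surface bundle is rational.
\end{proposition}
\begin{proof}
Suppose first that $\Gamma$ is very general. The Brauer classes with such a lift are those given by even theta characteristics on $\Gamma$. Each is the Clifford class of a net of quadrics in $\bP^5$ with discriminant $\Gamma$ and smooth base locus; see \cite[\S9]{vG}, \cite{IOOV} and \cite[\S3.1]{GvG}.

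Choose coordinates in which $[1:0:\dots:0]$ is a base point. Write the generators of the net as $x_0l_i(z)+r_i(z)$, with $l_i$ linear and $r_i$ quadratic. Hyperbolic reduction at this point gives the quadric surface bundle
\[
\Bigl\{\,(a,z)\in\bP^2\times\bP^4\ \Bigm|\ \sum a_il_i(z)=\sum a_ir_i(z)=0\,\Bigr\}\to\bP^2.
\]
It has the same discriminant and Clifford class as the net, and it projects birationally to $\bP^4$; see \cite{KS} and \cite[Corollary 4.11]{BKK}.

For arbitrary $\Gamma$, choose a conic bundle $P$ of class $b$ as in Lemma \ref{lem: conic bundles}, and extend it over a connected \'etale neighbourhood of $\Gamma$ in the space of smooth sextics. The construction of Section \ref{sec: model} gives a smooth projective family of fourfolds containing $X_P$. The class of the conic bundle is locally constant, so the very general member is rational by the first step. Rationality specialises in smooth proper families \cite{KT}, and hence $X_P$ is rational.
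\end{proof}

\subsection{Verra fourfolds with a prescribed lift}

We recall some facts from \cite[\S5.1]{JMM}. Let $V$ be a Verra fourfold whose first projection has discriminant $\Gamma$ and Clifford class $\alpha$. Let $h_1,h_2$ be the two hyperplane classes. The lattice
\[
A=\langle h_1^2,h_2^2,h_1h_2\rangle\simeq U(2)\oplus\langle2\rangle
\]
is primitive in the unimodular lattice $H^4(V,\bZ)$. The family of lines in the fibres induces Laszlo's exact sequence \cite{Las}
\begin{equation}\label{eq: laszlo}
0\to A^\perp\to(H^\perp)^-(-1)\xrightarrow{\ \gamma_V\ }\bF_2\to0.
\end{equation}
Here the first map is a Hodge isometry onto its image, and $\gamma_V$ restricts to $\alpha$ on $T(S)$.

Every homomorphism $H^\perp\to\bF_2$ has the form $\gamma_b(x)=x\cdot b$, with $b$ unique modulo $2$ and $H$. We call it \emph{even} if $b\cdot H$ is even. If $b\cdot H$ is odd, then the orthogonal projection of $b/2$ to $H^\perp_\bQ$ has order divisible by $4$ in the discriminant group of $\ker\gamma_b$. The discriminant group of $A^\perp$ is killed by $2$, so $\gamma_V$ is even.

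\begin{lemma}\label{lem: all lifts}
Let $b$ be a lift of $\alpha\neq0$ with $b\cdot H$ even. There is a Verra fourfold $V$ whose first projection has discriminant $\Gamma$ and which satisfies $\gamma_V=\gamma_b$.
\end{lemma}
\begin{proof}
Identify $\Br(\bP^2\setminus\Gamma)_2$ with $\Jac(\Gamma)_2$, and let $\res\colon\Jac(\Gamma)_2\to\Br(S)_2$ be the pullback map. Let $J$ be the set of $\eta\in\Jac(\Gamma)_2$ with $\res(\eta)\neq0$.

We claim that $h^0(\eta(1))=0$ for $\eta\in J$. Otherwise the square of a section of $\eta(1)$ is cut out by a reduced conic $c=0$. The equation $f$ of $\Gamma$ then restricts to a square on each component of this conic. So the quaternion algebra $(c,f)$ is ramified only along $\Gamma$, with residue $\eta$. It splits over $\bC(S)$, contradicting $\res(\eta)\neq0$.

It follows that each $\eta\in J$ comes from a symmetric $3\times3$ matrix of quadratic forms with determinant $f$ \cite[\S4]{Bea}. This matrix defines a Verra fourfold $V_\eta$ with Clifford class $\res(\eta)$; see \cite[\S9.8]{vG} and \cite[\S3]{JMM}. We obtain a map $\eta\mapsto\gamma_{V_\eta}$ from $J$ to the set $J'$ of even homomorphisms that do not vanish on $T(S)$.

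This map is injective. Indeed, the condition $h^0(\eta(1))=0$ is open, so $V_\eta$ deforms with $(\Gamma,\eta)$, and $\gamma_{V_\eta}$ is locally constant. For a nearby sextic of Picard rank one we have $\gamma_{V_\eta}=\res(\eta)$, and $\res$ is injective there.

It remains to count. Both $\Jac(\Gamma)_2$ and the group of even homomorphisms have order $2^{20}$. The even homomorphisms vanishing on $T(S)$ are the $\gamma_D$ with $D\in\NS(S)$ and $D\cdot H$ even. There are $2^{\rho(S)-1}$ of them if $H\cdot\NS(S)=2\bZ$, and $2^{\rho(S)-2}$ otherwise. By \cite[Theorem A]{JMM}, this is also the order of $\ker(\res)$. So $|J|=|J'|$, and the map is bijective.
\end{proof}

\begin{lemma}\label{lem: section}
Let $V$ be a Verra fourfold whose first projection has discriminant $\Gamma$. Write $\gamma_V=\gamma_b$ with $b^2\equiv0\pmod4$. If $b\cdot D$ is odd for some $D\in\NS(S)$, then one of the projections of $V$ has a rational section.
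\end{lemma}
\begin{proof}
Changing $b$ by an element of $2H^2(S,\bZ)$, we may assume that $b\cdot H=0$. Use \eqref{eq: laszlo} to identify $A^\perp$ with $\ker\gamma_b$, up to the sign of the form. The vectors
\[
u=D-\tfrac12(D\cdot H)H,\qquad u'=b/2
\]
lie in the dual of $A^\perp$. The first is a rational Hodge class. We have $u'^2\in\bZ$ and $u\cdot u'\notin\bZ$.

Since $H^4(V,\bZ)$ is unimodular, there are $a,a'\in A^\vee=\frac12A$ such that $z=a+u$ and $z'=a'+u'$ are integral. Then $a'^2\in\bZ$ and $a\cdot a'\notin\bZ$. The first condition forces $a'$ to be a combination of $h_1^2/2$ and $h_2^2/2$ modulo $A$. The second then shows that $z\cdot h_i^2=a\cdot h_i^2$ is odd for some $i$.

So $z$ is an integral Hodge class of odd degree on the fibres of the $i$-th projection. By Hassett's criterion, this projection has a rational section; see \cite[Propositions 2.1 and 2.3]{Has} and \cite[\S2.2]{Sin}.
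\end{proof}

\section{The rationality criterion and its applications}

\subsection{Proof of the criterion}

\begin{theorem}\label{thm: main}
Let $X$ be a quadric surface bundle of K3 type with associated twisted K3 surface $(S,\alpha)$. The following are equivalent.
\begin{enumerate}
\item The fourfold $X$ is rational.
\item There is a K3 surface $S'$ with $\Db(S,\alpha)\simeq\Db(S')$.
\item There is a K3 surface $S'$ and a Hodge isometry $T(S,\alpha)\simeq T(S')$.
\item Either $\alpha=0$, or $\alpha$ has a fine lift.
\item Either $\alpha=0$, or $W(\alpha)$ contains a hyperbolic pair.
\end{enumerate}
\end{theorem}
\begin{proof}
If $\alpha=0$, then the generic fibre has a rational point, and all five statements hold. Let $\alpha\neq0$. Conditions (2)--(5) are equivalent by Propositions \ref{prop: derived torelli} and \ref{prop: fine}. Condition (1) implies (3) by Proposition \ref{prop: obstruction}.

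Now let $b$ be a fine lift. In the elliptic case, $X$ is rational by Proposition \ref{prop: elliptic}. For a double plane with $b\cdot H$ odd, it is rational by Proposition \ref{prop: nets}. For a double plane with $b\cdot H$ even, take the Verra fourfold $V$ of Lemma \ref{lem: all lifts}. It has the same discriminant cover and Clifford class as $X$, so it is birational to $X$. It is rational by Lemma \ref{lem: section}.
\end{proof}

\begin{corollary}\label{cor: rank}
If $\rho(S)\geq11$, then $X$ is rational.
\end{corollary}
\begin{proof}
Otherwise $\alpha\neq0$, and $W=W(\alpha)$ has dimension at least $12$ and no hyperbolic pair. By Lemma \ref{lem: F2}, its radical $R$ has dimension at least $10$. But $R\subset W^\perp$, and $\dim W^\perp\leq10$. So $\dim R=10$ and $W=R^\perp$. Lemma \ref{lem: F2} now says that $q|_R=0$ and that $R^\perp/R$ is anisotropic. This is impossible, since $H^2(S,\bF_2)$ is a sum of eleven hyperbolic planes.
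\end{proof}

The deformation type of $(S,\iota)$ is determined by Nikulin's invariants $(r,a,\delta)$ of the invariant lattice $M\subset\NS(S)$ \cite{Nik83}. Here $r$ is the rank of $M$ and $a$ is the dimension of the radical of $M/2M$. We have $\delta=0$ if $q$ vanishes on this radical, and $\delta=1$ otherwise. There are $75$ types, and only $(10,10,0)$ has an irrational quotient.

\begin{corollary}\label{cor: nikulin}
There is an irrational quadric surface bundle of K3 type with invariants $(r,a,\delta)$ if and only if $(r,a,\delta)$ is one of
\[
(r,r,1)\ \text{ with }1\leq r\leq10,\qquad(2,2,0),\qquad(6,4,0).
\]
In particular, the bound in Corollary \ref{cor: rank} is sharp.
\end{corollary}
\begin{proof}
If $X$ is irrational, then $r\leq10$ and $M/2M\subset W(\alpha)$ has no hyperbolic pair. By Lemma \ref{lem: F2}, either $r=a$, or $r=a+2$ and $\delta=0$. In Nikulin's table, the first case gives the first eleven types of the statement. The second gives the lattices $U$, $U(2)\oplus D_4(-1)$ and $U\oplus E_8(-2)$. Of these, only the middle one has no hyperbolic pair modulo $2$, and it has type $(6,4,0)$.

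Conversely, take one of the twelve types and a surface with $\NS(S)=M$. If $r=a$, choose any $b\in(M/2M)^\perp$ outside $M/2M$; this is possible as $r\leq10$. Then the bilinear form vanishes on the span of $M/2M$ and $b$.

For the type $(6,4,0)$, choose such a $b$ with $q(b)=0$. This is possible, because $(M/2M)^\perp$ modulo its radical has dimension $12$. In both cases $b$ defines a class $\alpha\neq0$ for which $W(\alpha)$ has no hyperbolic pair.
\end{proof}

\subsection{Kuznetsov's conjecture for Verra fourfolds}

\begin{theorem}\label{thm: verra}
For a smooth Verra fourfold $V$, the following are equivalent.
\begin{enumerate}
\item The fourfold $V$ is rational.
\item There is a K3 surface $S'$ with $\cA_V\simeq\Db(S')$.
\item There is a K3 surface $S'$ and a Hodge isometry $T(V)\simeq T(S')^-(-1)$.
\end{enumerate}
If one of the discriminant sextics is smooth, with double plane $S$, they are also equivalent to:
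\begin{enumerate}
\item[(4)] One of the projections of $V$ has a rational section, or there are $D,E\in\NS(S)$ with $D^2\equiv0\pmod4$ and $D\cdot E$ odd.
\end{enumerate}
\end{theorem}
\begin{proof}
The equivalence of (1), (2) and (3) follows from Theorem \ref{thm: main}, Example \ref{ex: sextics} and Corollary \ref{cor: T flat}.

For (4), we may assume that the smooth sextic is the first one and that neither projection has a rational section. Then $\alpha\neq0$. Write $\gamma_V=\gamma_b$. Since $b\cdot H$ is even, we have $q(b+H)=q(b)+1$, so we may take $q(b)=0$. By Lemma \ref{lem: section}, the class $b$ lies in the radical of $W(\alpha)$. Hence $W(\alpha)$ has a hyperbolic pair if and only if $\NS(S)/2\NS(S)$ has one.
\end{proof}

\begin{remark}
By Proposition \ref{prop: derived torelli} and Corollary \ref{cor: T flat}, two smooth Verra fourfolds have equivalent Kuznetsov components if and only if their transcendental lattices are Hodge isometric. So every Verra fourfold satisfies derived Torelli in the sense of \cite[Question 7.3(1)]{JMM}.
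\end{remark}

\subsection{Birational bundles and the Verra involution}

\begin{theorem}\label{thm: birational torelli}
Let $X$ and $X'$ be birational quadric surface bundles of K3 type, with associated twisted K3 surfaces $(S,\alpha)$ and $(S',\alpha')$. Then either both are rational, or $\Db(S,\alpha)\simeq\Db(S',\alpha')$.
\end{theorem}
\begin{proof}
Suppose that $X$ is irrational. By Theorem \ref{thm: main}, the lattice $T(S,\alpha)$ is not the transcendental lattice of a K3 surface. By Propositions \ref{prop: obstruction} and \ref{prop: T}, it is an orthogonal summand of the Hodge lattice $T(S',\alpha')$. The latter is irreducible over $\bQ$, so the two are Hodge isometric. Now apply Proposition \ref{prop: derived torelli}.
\end{proof}

Finally, consider the divisors $\cC_{M_{2,n}}\subset\cC_8$ on which the Verra involution is defined in \cite[\S9]{JMM}.

\begin{corollary}\label{cor: involution}
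Let $n>2$ be even, with $4n-3$ a prime power, and let $X\in\cC_{M_{2,n}}$ be very general. Up to isomorphism, exactly two smooth cubic fourfolds containing a plane are birational to $X$: the fourfold $X$ itself and its image under the Verra involution.
\end{corollary}
\begin{proof}
The fourfold $X$ is irrational \cite[Corollary 1.2]{Sin}. By Theorem \ref{thm: birational torelli}, any smooth cubic fourfold that contains a plane and is birational to $X$ is a Fourier--Mukai partner of $X$. By \cite[Theorem 9.9]{JMM}, there are exactly two such partners. They are exchanged by the Verra involution, and they are birational.
\end{proof}

\end{document}
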